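\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\capa}{cap}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\Ent}{\mathsf H}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\dash}{\smallskip\noindent--\ }

\title{A structure theorem for invariant polynomials\\ and the capacity of BCH codes on symmetric channels}
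\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that binary BCH codes of length $2^m$, with $m$ prime, achieve capacity under bit-MAP decoding on the binary symmetric channel with any crossover probability $0.018\le p<\frac12$. More generally, they achieve capacity on every binary memoryless symmetric channel of capacity at most $0.87$. The only property of the code that we use, besides linearity, is its symmetry. The result holds for all doubly transitive linear codes whose point stabilizers satisfy a quasirandomness condition, and in particular for all affine-invariant codes of these lengths.

The main tool is a structure theorem for functions on the boolean cube which are invariant under such a group. If a partial derivative of an invariant function has bounded norm and bounded total influence, then it is asymptotically a function of polynomials with Gaussian moments. Moreover, once the invariant polynomials are fixed, more than half of its remaining variance is linear in the other ones.
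\end{abstract}

\section{Introduction}

We prove that symmetry alone can force a binary linear code to achieve capacity on the binary symmetric channel. Let $C$ be an extended BCH code of length $2^m$, with $m$ prime, and let $h$ be the binary entropy function. We show that if $0.018\le p<\frac12$ and the rate of $C$ tends to a limit
\begin{equation}\label{eq:shannon}
R<1-h(p),
\end{equation}
then the bit error probability of $C$ on $\mathrm{BSC}(p)$ tends to zero. By Shannon's converse, the right hand side of (\ref{eq:shannon}) cannot be increased for any code.

On the erasure channel the corresponding fact holds for all doubly transitive codes \cite{KKMPSU}. There the recovery of a bit is a monotone event, and sharp threshold theorems apply. On the binary symmetric channel the optimal estimate $f$ of a bit from the other received bits is a real-valued function of the noise. Small influences do not prevent such a function from changing slowly with $p$. It could be, for instance, a smooth function of a few polynomials of low degree. We exclude this as follows. Write $\theta=1-2p$ and $u=\artanh(\theta f)$, and ignore for now the polynomials which are invariant under the group of the code.

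\begin{itemize}
\item If the threshold is not sharp, then $u$ is a nonconstant function of polynomials which behave as independent Gaussians.

\item The function $u$ is a partial derivative of an invariant function, the logarithm of the output distribution. This arranges the variables of a typical monomial in a tree. By symmetry, most of the variables are leaves. It follows that \emph{more than half} of the variance of $u$ is linear in the Gaussians.

\item A Gaussian can be shifted by adding a known vector of small weight to the received word, and such a modification cannot improve an optimal decoder. It follows that $u$ and $\theta^{-1}\log\cosh u$ have the same linear part.

\item For $\theta\le\tanh 2$, the variance of $\the ta^{-1}\log\cosh u$ is \emph{at most half} of that of $u$. This is a contradiction.
\end{itemize}

Three limitations should be stated at once.

\dash We do not treat rates above $0.87$. This restriction enters only in the last step above.

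\dash We do not treat all doubly transitive codes. Our hypothesis on the group (Definition~\ref{def:rigid}) fails for the groups of quadratic residue codes, and for the affine groups of BCH codes with $m$ even.

\dash We bound the bit error, not the block error, and the proof gives no rate of convergence.

\subsubsection*{Related work}

\dash Kirshner and Samorodnitsky \cite{KS} showed that Krawchouk polynomials nearly maximize the moment ratios of polynomials of a given degree. They deduced bounds on noise stability and on the behavior of codes on the binary symmetric channel. We also pass from moments of polynomials to codes, but the relevant polynomials lie at the opposite extreme: their moments are Gaussian.

\dash Samorodnitsky's inequality for norms of noisy functions \cite{Sam} converts the erasure theorem of \cite{KKMPSU} into bounds on weight distributions. This shows that doubly transitive codes, under conditions on the rate or the minimal distance, correct a constant fraction of random errors \cite{SS,HSS}. See also \cite{RS,KH}. The thresholds obtained in this way are bounded away from capacity.

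\dash Reed--Muller codes achieve capacity on all binary memoryless symmetric channels, by Reeves and Pfister \cite{RP} for the bit error and by Abbe and Sandon \cite{AS} for the block error. These proofs use the nesting of short Reed--Muller codes in longer ones, as explained in \cite{PR}. To our knowledge, BCH codes were not known to achieve capacity on $\mathrm{BSC}(p)$ for any $0<p<\frac12$.

\dash Several ingredients are not new. Central limit theorems for polynomials with small contractions are due to de Jong \cite{dJ} and to Nualart and Peccati \cite{NP}. Decompositions of general polynomials into such pieces were developed by Kane \cite{Kane} and by De and Servedio \cite{DS}. Lemmas~\ref{lem:split} and~\ref{lem:moments} are versions of these results. Expansions indexed by trees are familiar from the analysis of message passing, see \cite{JP}. Controlling posterior covariances by a derivative with respect to the channel is standard, see \cite{Mon,RP}, and so is the use of proper scoring rules \cite{Sav}. What we believe to be new is the lower bound on the linear part in Theorem~\ref{thm:structure}, and its use against the optimality of the decoder.

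\subsubsection*{Organization of the paper}

Definitions are given in Section~\ref{sec:background}, and the results are stated and discussed in Section~\ref{sec:results}. Section~\ref{sec:tools} collects facts about tensors, moments and posterior expectations. The results about codes are derived from Theorem~\ref{thm:structure} in Section~\ref{sec:proofs}, and Theorem~\ref{thm:structure} is proved in Section~\ref{sec:structure}. The Appendix contains the proof of the variance inequality.

\subsection{Background, definitions, and notation}\label{sec:background}

\subsubsection{Codes and the extrinsic estimate}

Let $[n]=\{0,\dots,n-1\}$. We view $\{-1,1\}^n$ as a group under coordinatewise multiplication, so that a linear code $C$ is a subgroup. Its rate is $\frac1n\log_2|C|$. A uniformly random codeword is denoted by $X$, and the channel output by $Y$. The \emph{bit error} is the average over $j$ of the error probability of the best guess of $X_j$ given $Y$.

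A binary memoryless symmetric (BMS) channel $W$ is a binary symmetric channel whose crossover probability $P\in[0,\frac12]$ is random and known to the receiver. Its capacity is $\capa(W)=1-\E h(P)$. We write $\Ent$ for Shannon entropy in bits.

For $0<\theta<1$, let $\mu_\theta$ be the product measure on $\{-1,1\}^n$ whose coordinates have mean $\theta$. On $\mathrm{BSC}(\frac{1-\theta}2)$ we have $Y=XZ$ with $Z\sim\mu_\theta$. Let $Y_{\sim0}$ be $Y$ without its coordinate $0$. The \emph{extrinsic estimate} is
\[
f_\theta(y)=\E[X_0\mid Y_{\sim0}=y_{\sim0}]
=\frac{\sum_{c\in C}c_0\prod_{j\ne0}(1+\theta c_jy_j)}{\sum_{c\in C}\prod_{j\ne0}(1+\theta c_jy_j)}.
\]
Call a function $v$ on the cube \emph{odd} if it does not depend on $z_0$ and $v(cz)=c_0v(z)$ for all $c\in C$. The function $f_\theta$ is odd. We set
\[
M(\theta)=\E f_\theta(Y)^2=\E f_\theta(Z)^2 .
\]
The bit error of a transitive code is at most $\frac12(1-M(\theta))$.

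\subsubsection{Rigid groups}

We write $G_x$ for the stabilizer of a point $x$ in a permutation group $G$.

\begin{definition}\label{def:rigid}
A permutation group $G$ on $[n]$ is \emph{$r$-rigid} if it has a doubly transitive normal subgroup $H$ such that $H_0$ acts trivially in every real representation of $G_0$ of dimension at most $r$. A sequence of groups is \emph{admissible} if $n\to\infty$ and the groups are $r$-rigid with $r\to\infty$. A sequence of linear codes is admissible if it is invariant under an admissible sequence of groups.
\end{definition}

\begin{example}\label{ex:affine}
Let $G$ be the group of maps $x\mapsto ax^{2^i}+b$ of $\mathbb F_{2^m}$, with $a\ne0$, and let $H$ consist of those with $i=0$. Then $G$ is $r$-rigid whenever $r$ is smaller than every prime factor of $m$. Indeed, if a character $\psi$ of $H_0=\mathbb F_{2^m}^*$ occurs in a representation of $G_0$ of dimension at most $r$, then so do $\psi^2,\psi^4,\dots$. The size of this orbit divides $m$ and is at most $r$. Hence $\psi^2=\psi$, and $\psi$ is trivial.

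A binary cyclic code of odd length is invariant under the multiplier $2$. So every affine-invariant extended cyclic binary code is invariant under $G$. This includes the extended primitive narrow-sense BCH codes.
\end{example}

\subsubsection{Polynomials and tensors}\label{sec:tensors}

Let $\partial_jv=\frac12(v|_{z_j=1}-v|_{z_j=-1})$. Under $\mu_\theta$, put $\chi_j=(z_j-\theta)/\sqrt{1-\theta^2}$. The products $\chi_S=\prod_{j\in S}\chi_j$ form an orthonormal basis, and
\[
(1-\theta^2)\sum_j\E(\partial_jv)^2=\sum_S|S|\,\widehat v(S)^2 .
\]
We call this quantity the \emph{total influence} of $v$.

It is convenient to take limits in $n$ along a fixed nonprincipal ultrafilter. For a finite set $S$ of \emph{positions}, let $\cE_S$ be the ultraproduct of the spaces $\ell^2([n]^S)$. This is the Hilbert space of bounded sequences of tensors, with the limiting inner product, modulo sequences of norm zero. We call its elements tensors of order $|S|$, and usually suppress $n$.

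If $S=A\sqcup B$, the Hilbert tensor product $\cE_A\otimes\cE_B$ is a closed subspace of $\cE_S$. A tensor is orthogonal to it if and only if, viewed as an $[n]^A\times[n]^B$ matrix, it has operator norm tending to zero. A tensor is \emph{primitive} if this holds for all partitions of $S$ into two nonempty sets. Let $\cP_S$ be the space of primitive tensors. A tensor $t$ is \emph{spread} if
\[
\max_y\|t\,1_{x_i=y}\|\to0\quad\text{and}\quad\|t\,1_{x_i=x_k}\|\to0\qquad\text{for all positions } i\ne k,
\]
where for order one only the first condition is imposed. For a tensor $t$ of order $k$ and i.i.d.\ centered variables $\xi_0,\dots,\xi_{n-1}$, let
\[
I_\xi(t)=\sum_{x_1,\dots,x_k\ \text{distinct}}t(x_1,\dots,x_k)\,\xi_{x_1}\cdots\xi_{x_k}.
\]

\subsection{Our results}\label{sec:results}

\subsubsection{Capacity}

\begin{theorem}\label{thm:capacity}
Let $W$ be a BMS channel, and let $(C_n)$ be an admissible sequence of linear codes whose rates converge to
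\[
R<\min\{\capa(W),\,0.87\}.
\]
Then the bit error of $C_n$ on $W$ tends to zero.
\end{theorem}

\begin{corollary}\label{cor:bch}
The conclusion of Theorem~\ref{thm:capacity} holds for primitive narrow-sense BCH codes of length $2^m-1$ and for their extensions, as $m\to\infty$ through primes.
\end{corollary}

\noindent\textbf{Discussion.}

\dash There are such BCH codes with any prescribed limiting rate \cite{KKMPSU}. For $0.018\le p\le\frac12$ we have $1-h(p)<0.87$, so we obtain (\ref{eq:shannon}). For example, BCH codes of rate $\frac12$ attain the Shannon limit $p\approx0.11$.

\dash By Example~\ref{ex:affine}, it suffices that the least prime factor of $m$ tends to infinity. The theorem then applies to every affine-invariant extended cyclic code, for instance to the duals of extended BCH codes.

\subsubsection{A zero-one law}

Theorem~\ref{thm:capacity} is a consequence of the following sharp threshold statement. Here $M_n$ is the function $M$ of the code $C_n$.

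\begin{theorem}\label{thm:zero-one}
Let $(C_n)$ be admissible, and let $0<a<b\le\tanh2$. Then
\[
M_n(a)\,\big(1-M_n(b)\big)\to0 .
\]
\end{theorem}

\noindent\textbf{Discussion.}

\dash If the other coordinates carry a nonvanishing amount of information about a bit, then on any fixed better channel they determine it with high probability.

\dash The value $\theta=\tanh2$ corresponds to $p=1/(1+e^4)$ and to capacity $0.87002\ldots$

\subsubsection{Derivatives of invariant functions}

The next theorem does not involve codes, and it holds for all $0<\theta<1$.

\begin{theorem}\label{thm:structure}
Let $(G)$ be an admissible sequence of groups, with normal subgroups $H$ as in Definition~\ref{def:rigid}. Let $\Psi$ be a $G$-invariant function on $\{-1,1\}^n$. Assume that $u=\partial_0\Psi$ has bounded $\ell_2$ norm and bounded total influence under $\mu_\theta$. Then there are
\begin{itemize}
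\item at most countably many symmetric, spread, primitive tensors $q_a$, each labeled \emph{global} or \emph{local}, such that the global ones are $H$-invariant and the polynomials $Q_a=I_\chi(q_a)$ are orthonormal in the limit;
\item a square integrable function $\phi$ of independent standard Gaussians $g=(g_a)$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item For every polynomial $P$ we have $\|u-P(Q)\|_2\to\|\phi-P\|_2$.
\item If $\phi^{[k]}$ is the part of Hermite degree $k$ of $\phi$, then $\sum_kk\|\phi^{[k]}\|_2^2<\infty$.
\item Let $\phi_N$ be the part of $\phi$ of Hermite degree $N$ in the local variables, and of arbitrary degree in the global ones. Then either $\phi=\phi_0$, or
\begin{equation}\label{eq:half}
\|\phi_1\|_2^2>\sum_{N\ge2}\|\phi_N\|_2^2 .
\end{equation}
\end{enumerate}
\end{theorem}

\noindent\textbf{Discussion.}

\dash The main content is (\ref{eq:half}). An arbitrary function of small influences can be, say, the centered square of a local polynomial. A derivative of an invariant function cannot.

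\dash To see the reason, consider $\Psi=\sum_j\chi_jR_j^2$, where the $R_j$ are generic quadratic forms. A typical monomial has five variables. Differentiation in the central one leaves a product of two Gaussian factors. Differentiation in any of the other four leaves a single primitive polynomial.

\dash Double transitivity alone is not enough. Take $R_j=n^{-1/2}\sum_i\big(\frac{i-j}n\big)\chi_i$, with the Legendre symbol modulo a prime $n$. Then the trees may be paths, and long paths have few leaves. Rigidity excludes such linear forms.

\section{Tensors, moments, and posterior expectations}\label{sec:tools}

\subsection{Primitive factors}

\begin{lemma}\label{lem:split}
We have an orthogonal decomposition
\[
\cE_S=\bigoplus_\pi\ \bigotimes_{B\in\pi}\cP_B
\]
over the set partitions $\pi$ of $S$. The subspace $\cE_B\otimes\cE_{S\setminus B}$ is the sum of the terms in which $B$ is a union of blocks. The components of a spread tensor are spread, and lie in the closed span of products of spread primitive tensors.
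\end{lemma}

\begin{proof}
The summands span $\cE_S$, by induction on $|S|$ and the definition of $\cP_S$. If $\pi\ne\pi'$, we may assume that a block $B'$ of $\pi'$ cuts a block of $\pi$. Consider a product of primitive tensors along $\pi$ as an $[n]^{B'}\times[n]^{S\setminus B'}$ matrix. Its operator norm is the product of the operator norms of the factors, and one of these tends to zero. So it is orthogonal to the summand of $\pi'$. The second claim follows by applying the first to $B$ and to $S\setminus B$.

Spread tensors form a closed subspace. Their products are spread, and so are their contractions with arbitrary tensors. The projection of $t$ on $\cE_B\otimes\cE_{S\setminus B}$ has a singular value expansion whose vectors are contractions of $t$. So these projections preserve spread tensors, and hence so do the projections on the summands. Finally, an element of $\bigotimes_B\cP_B$ lies in the tensor product of the closed spans of its own contractions.
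\end{proof}

\subsection{Gaussian moments}

We write $:\!g_1\cdots g_r\!:$ for the Wick product of jointly Gaussian variables. For independent standard Gaussians, with repetitions allowed, it is the corresponding product of Hermite polynomials. We use the same notation for this polynomial evaluated at other variables.

\begin{lemma}\label{lem:moments}
Let $(\xi_j,\xi_j',\dots)$, $j\in[n]$, be independent copies of a fixed bounded centered random vector. Let $q$ range over countably many symmetric, spread, primitive tensors. Then the variables $I_\xi(q),I_{\xi'}(q),\dots$ converge jointly, with all moments, to a centered Gaussian family. The limiting covariance of $I_\xi(q)$ and $I_{\xi'}(q')$ is $k!\ip{q,q'}(\E\xi_0\xi_0')^k$ if both tensors have order $k$, and is zero if their orders differ. Moreover,
\[
\big\|I_\xi(q_1\otimes\dots\otimes q_r)\ -:\!I_\xi(q_1)\cdots I_\xi(q_r)\!:\big\|_2\to0 .
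\]
\end{lemma}

\begin{proof}
Let $t_1,\dots,t_s$ be products of the given tensors, with their diagonal entries set to zero. By the moment-cumulant formula, $\E\prod_lI(t_l)$ is a sum over partitions $\tau$ of the set of all positions. Here $\tau$ has no singletons, and no block contains two positions of the same $t_l$. The term of $\tau$ is a product of joint cumulants times the \emph{contraction}, which is the sum of $\prod_lt_l$ over all assignments of indices constant on the blocks.

A contraction is at most $\prod_l\|t_l\|$ in absolute value. This follows by fixing the index of one block at a time and applying Cauchy--Schwarz, since each index occurs in at least two tensors. In particular we may restore the diagonal entries, which have vanishing norm, and view the contraction as one of the primitive factors.

If an index occurs in three factors, the same argument gains a factor $\max_y\|q\,1_{x_i=y}\|\to0$. So assume that all blocks are pairs. Suppose that a factor $q$ shares some, but not all, of its indices with a factor $q'$. Summing over these indices first gives a tensor of norm at most $\|q\|_{\rm op}\|q'\|\to0$, and the term vanishes in the limit.

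What remains is a sum over perfect matchings of the factors, with no pair inside one $t_l$, of products of the stated covariances. This is the formula for the moments of Wick products of Gaussians \cite[Chapter~3]{Janson}. Both claims follow, the second by expanding the square.
\end{proof}

\subsection{Global and local tensors}\label{sec:types}

Fix an admissible sequence of groups. The ultraproduct groups $\mathbf G,\mathbf H,\mathbf G_x,\mathbf H_x$, where $x\in\{0,1\}$, act orthogonally on $\cE_S$ and preserve the decomposition of Lemma~\ref{lem:split}. A vector fixed by one of these groups has an invariant representative, obtained by averaging.

Let $\cC_S^x$ be the closed span of the finite dimensional $\mathbf G_x$-invariant subspaces of $\cE_S$. Define $\cC_S^*$ in the same way using $\mathbf G$. We recall a standard fact: this \emph{compact part} of a tensor product of representations is the tensor product of their compact parts. (The partial traces of an invariant projection of finite rank are compact invariant operators.)

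\begin{lemma}\label{lem:types}
\begin{enumerate}
\item A finite dimensional subspace invariant under $\mathbf G$, or under $\mathbf G_x$, is represented by subspaces of the same dimension invariant under $G$, or under $G_x$.
\item The group $\mathbf H_x$ fixes $\cC^x_S$ pointwise, and $\mathbf H$ fixes $\cC_S^*$ pointwise.
\item The projection of $t\in\cC^x_S$ on $\cC_S^*$ is its average $\bar t$ over $H$.
\item The space $\cC_S^0\ominus\cC_S^*$ is orthogonal to $\cC_S^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let projections $\Pi_n$ of the given rank represent the subspace. Invariance under all sequences of group elements means that $\max_\gamma\|\gamma\Pi_n\gamma^{-1}-\Pi_n\|_{\rm HS}\to0$. Average $\Pi_n$ over the group and take the spectral projection for the eigenvalues above $\frac12$. This proves the first claim. The second follows from rigidity, since $H$ is generated by its point stabilizers.

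Averaging over $H$ is an orthogonal projection which commutes with $G$, and $G=HG_x$. Hence $\bar t\in\cC_S^*$. Also $t-\bar t$ is orthogonal to all $\mathbf H$-fixed vectors. This proves the third claim.

For the last claim, take an $H_0$-invariant $t$ and an $H_1$-invariant $t'$. By double transitivity, $\ip{\gamma t,\gamma't'}=\ip{t,t'}$ for all $\gamma,\gamma'\in H$ with $\gamma(0)\ne\gamma'(1)$. So $\ip{t,t'}=\ip{\bar t,\bar t'}+O(1/n)$.
\end{proof}

Accordingly, each $\cP_B$ is an orthogonal sum of four subspaces: its intersections with $\cC_B^*$, with $\cC_B^0\ominus\cC^*_B$ and with $\cC_B^1\ominus\cC_B^*$, and the remainder. We say that they have \emph{types} $*$, $0$, $1$ and ``other''. Thus $\cE_S$ is an orthogonal sum over partitions with typed blocks.

For $B\subseteq S$, let $\Pi_B^*$, $\Pi^0_B$, $\Pi_B^1$ be the projections on $\cC_B^*\otimes\cE_{S\setminus B}$, $\cC_B^0\otimes\cE_{S\setminus B}$, $\cC_B^1\otimes\cE_{S\setminus B}$. By the standard fact above, $\Pi_B^*$ keeps exactly the summands in which $B$ is a union of blocks of type $*$. Likewise, $\Pi_B^x$ keeps those in which $B$ is a union of blocks of types $*$ and $x$. In particular, \emph{all these projections commute}.

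\subsection{Properties of the extrinsic estimate}

Let $C$ be invariant under a doubly transitive group $H$. Let $\kappa_j$ be the covariance of $X_0$ and $X_j$ given all outputs other than $Y_0$ and $Y_j$. Put $\epsilon(\theta)=\E\kappa_j^2$, which does not depend on $j\neq0$. Constants in this subsection may depend on $\theta$.

\begin{lemma}\label{lem:russo}
We have $M'(\theta)\ge2\theta(n-1)\epsilon(\theta)$. For $j\ne0$, both $\E(\partial_jf_\theta)^2$ and $\E\Cov(X_0,X_j\mid Y)^2$ are $O(\epsilon(\theta))$. If $\theta<\eta$, and $Z\sim\mu_\eta$ and $Z'\sim\mu_{\theta/\eta}$ are independent, then
\begin{equation}\label{eq:martingale}
\E\big(f_\eta(Z)-f_\theta(ZZ')\big)^2=M(\eta)-M(\theta).
\end{equation}
\end{lemma}

\begin{proof}
Give coordinate $j$ its own parameter $\theta_j$. Let $a$ and $b$ be the means of $X_0$ and $X_j$ given the outputs other than $Y_0,Y_j$. By Bayes' rule,
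\[
f=a+\frac{\theta_jy_j\kappa_j}{1+\theta_jy_jb},\qquad
\E f^2=\E a^2+\E\frac{\theta_j^2\kappa_j^2}{1-\theta_j^2b^2}.
\]
This gives the bounds on $M'$ and on $\partial_jf$. The covariance of two signs is four times the determinant of their table of probabilities. Conditioning on $Y_0,Y_j$ rescales the rows and columns of the table by bounded factors, which gives the bound on the covariance. Finally, $f_\theta(YZ')$ is the conditional expectation of $f_\eta(Y)$ given $(YZ')_{\sim0}$. This and oddness give (\ref{eq:martingale}).
\end{proof}

For odd $v$ we have $\E v(Z)=\E X_0v(Y)=\E f_\theta(Z)v(Z)$. We need this identity in the presence of an invariant weight.

\begin{lemma}\label{lem:weight}
Let $n\to\infty$ and $\epsilon(\theta)\to0$. Let $F$ be a bounded $H$-invariant function with $\E(\partial_0F)^2\to0$. Then, under $\mu_\theta$,
\[
\E[Fv]=\E[Ff_\theta v]+o(1),
\]
uniformly over odd functions $v$ with $|v|\le2$.
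\end{lemma}

\begin{proof}
Let $\mathcal O$ be the $\sigma$-algebra generated by the coset $ZC$. Given $\mathcal O$, the vector $Z$ is distributed as $zX$ given $Y=z$, for any $z$ in the coset. Its conditional covariance matrix $K$ therefore satisfies $\E\|K\|_{\rm HS}^2\le n+O(n^2\epsilon)=o(n^2)$. By transitivity,
\[
\E\Cov(Z_0,F\mid\mathcal O)^2=\frac1n\sum_j\E\Cov(Z_j,F\mid\mathcal O)^2\le\frac{\|F\|_\infty^2}n\,\E\|K\|_{\rm op}\to0 .
\]
Write $f=f_\theta$. By Bayes' rule,
\[
z_0-\E[Z_0\mid\mathcal O]=z_0-\frac{\theta+z_0f}{1+\theta z_0f}=\frac{(z_0-\theta)(1-f)}{1+\theta z_0f}.
\]
Multiply this by $F$ and by the bounded $\mathcal O$-measurable function $(1+\theta z_0f)z_0v$. We get $\E[(1-\theta z_0)(1-f)vF]=o(1)$. Averaging over $z_0$ shows that the left hand side is $(1-\theta^2)\E[(1-f)vF]+o(1)$.
\end{proof}

\section{Proofs of the results about codes}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:capacity} and Corollary~\ref{cor:bch}}

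Choose $R'$ with $R<R'<\min\{\capa(W),0.87\}$. Let $\mathrm{BSC}(\frac{1-b}2)$ have capacity $R'$, so that $b<\tanh2$. Choose $a<b$ such that $p=\frac{1-a}2$ satisfies $1-h(p)>R$. On $\mathrm{BSC}(p)$, transitivity and the inequality $h(\frac{1+x}2)\ge1-x^2$ give
\[
\log_2|C_n|+nh(p)\ \ge\ \Ent(Y)\ \ge\ n\Ent(Y_0\mid Y_{\sim0})\ =\ n\E h\Big(\frac{1+af_a}2\Big)\ \ge\ n\big(1-M_n(a)\big).
\]
Hence $\liminf M_n(a)>0$. By Theorem~\ref{thm:zero-one}, $M_n(b)\to1$. By Fano's inequality, $\Ent(X\mid Y)=o(n)$ on the binary symmetric channel of capacity $R'$.

The passage to $W$ is standard, see \cite{Sas} and \cite[Section~4.4]{Kasai}. For every input distribution, a BMS channel has mutual information at least that of the binary symmetric channel of the same capacity. This follows from the convexity in Mrs.\ Gerber's lemma \cite{WZ}. Since $I(X;Y)=I(X;Y_{\sim j})+I(X_j;Y_j\mid Y_{\sim j})$, we may replace the channels one coordinate at a time. So $\Ent(X\mid Y)=o(n)$ on every BMS channel of capacity $R'$.

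Apply this to $W$ followed by independent erasures of probability $\delta=1-R'/\capa(W)$. Now let $Y$ be the output of $W$, and let $J$ be the erased set. The quantity $I(X;Y_j\mid Y_S)=I(X_j;Y_j)-I(Y_S;Y_j)$ decreases as $S\not\ni j$ grows. Therefore
\[
o(n)=\E_J\Ent(X\mid Y_{J^c})\ \ge\ \E_JI(X;Y_J\mid Y_{J^c})\ \ge\ \delta n\,I(X_0;Y_0\mid Y_{\sim0}).
\]
By concavity, an input with distribution $(q,1-q)$ has mutual information at least $2\capa(W)\min\{q,1-q\}$. So the error in guessing $X_0$ from $Y_{\sim0}$ tends to zero. This proves the theorem.

The corollary for extended codes follows from Example~\ref{ex:affine}. Deleting a coordinate increases $\Ent(X\mid Y)$ by at most one bit, and the last step used only transitivity. So it holds for the cyclic codes as well. \qed

\subsection{Proof of Theorem~\ref{thm:zero-one}}

Suppose that the claim fails. Pass to a subsequence along which $\sum1/n<\infty$ and the increasing functions $M_n$ converge pointwise to a function $M$ with $M(a)>0$ and $M(b)<1$. By Lemma~\ref{lem:russo}, the integrals $\int_a^bn\epsilon_n$ are bounded. Hence $\epsilon_n(\eta)\to0$ for almost every $\eta\in(a,b)$. By Fatou's lemma, there is a continuity point $\theta\in(a,b)$ of $M$ with $\liminf n\epsilon_n(\theta)<\infty$. Pass to a further subsequence along which $n\epsilon_n(\theta)$ is bounded, and take the ultrafilter on this subsequence. Note that
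\begin{equation}\label{eq:between}
0<M(\theta)<1 .
\end{equation}

Let $\beta=\artanh\theta<2$, and consider the invariant function
\[
\Psi(z)=\log\sum_{c\in C}\prod_j(1+\theta c_jz_j).
\]
It is the sum of $\log(1+\theta z_0f_\theta)$ and a function which does not depend on $z_0$. So
\[
u=\partial_0\Psi=\artanh(\theta f_\theta).
\]
This function is odd and bounded by $\beta$, and by Lemma~\ref{lem:russo} it has bounded total influence. Let $Q_a$ and $\phi$ be given by Theorem~\ref{thm:structure}. By Lemma~\ref{lem:moments} and the first claim of that theorem, $(u,Q)$ converges in law to $(\phi(g),g)$. Write $g_*$ for the global variables, and put
\[
s(v)=\frac{v\tanh v}{\theta},\qquad \lambda(v)=\frac{\log\cosh v}{\theta}.
\]
We need three claims.

\begin{proposition}\label{pro:calibrated}
We have $\E\big[\phi\ \big|\ |\phi|,g_*\big]=s(|\phi|)$.
\end{proposition}

\begin{proposition}\label{pro:shift}
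The functions $\phi$ and $\lambda(\phi)$ have the same part of degree one in the local variables.
\end{proposition}

\begin{proposition}\label{pro:variance}
Let $0<\beta\le2$ and $\theta=\tanh\beta$. If a random variable $U\in[-\beta,\beta]$ satisfies $\E[U\mid|U|]=s(|U|)$, then $\Var\lambda(U)\le\frac12\Var U$.
\end{proposition}

We first complete the proof. Apply Proposition~\ref{pro:variance} conditionally on $g_*$, as Proposition~\ref{pro:calibrated} allows. Together with Proposition~\ref{pro:shift}, this gives
\[
\|\phi_1\|_2^2\ \le\ \E\Var(\lambda(\phi)\mid g_*)\ \le\ \frac12\E\Var(\phi\mid g_*)\ =\ \frac12\sum_{N\ge1}\|\phi_N\|_2^2 .
\]
So (\ref{eq:half}) fails, and $\phi$ is a function of $g_*$. Proposition~\ref{pro:calibrated} now says that $\phi=s(|\phi|)$, and hence $\phi\in\{0,\beta\}$.

A two-valued function satisfying the second claim of Theorem~\ref{thm:structure} is constant. Indeed, let $g'$ be an independent copy of $g$, and let $g^\alpha=g\cos\alpha+g'\sin\alpha$. Then
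\[
\E\big(\phi(g)-\phi(g^\alpha)\big)^2=2\sum_k(1-\cos^k\alpha)\|\phi^{[k]}\|_2^2=O(\alpha^2).
\]
Dividing $[0,\pi/2]$ into $L$ equal steps gives $\Pr\{\phi(g)\ne\phi(g')\}=O(1/L)$ for every $L$.

Thus $M(\theta)=\theta^{-2}\E\tanh^2\phi$ is $0$ or $1$, contradicting (\ref{eq:between}). \qed

\medskip
Proposition~\ref{pro:variance} is proved in the Appendix. In the other two proofs, $F$ is a nonnegative bounded Lipschitz function of finitely many global variables. If we evaluate it at the polynomials $I_\xi(q_a)$, where $\xi_j$ is a fixed centered function of $z_j$, we obtain a weight satisfying the assumptions of Lemma~\ref{lem:weight}. This is because the global tensors are $H$-invariant and spread.

\subsubsection*{Proof of Proposition~\ref{pro:calibrated}}

Let $w$ be a continuous function with $|w|\le1$. Apply Lemma~\ref{lem:weight} to the odd function $v=u\,w(|u|)$ and the weight $F(Q)$. Since $f_\theta u=s(|u|)$, in the limit we get
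\[
\E\big[F(g_*)\,w(|\phi|)\,\big(\phi-s(|\phi|)\big)\big]=0 .
\]
This holds for all $F$ and $w$, which proves the claim. \qed

\subsubsection*{Proof of Proposition~\ref{pro:shift}}

Let $\ell(v)=v-\lambda(v)$, and fix a local index $a$. The functions $F(g_*)g_a$ span a dense subspace of the functions of local degree one. So it suffices to show that
\begin{equation}\label{eq:envelope}
\E\big[F(g_*)\,\ell(\phi)\,g_a\big]=0 .
\end{equation}

Take $\eta\in(\theta,b)$ with $\epsilon_n(\eta)\to0$. Let $Z\sim\mu_\eta$ and $Z'\sim\mu_{\theta/\eta}$ be independent, so that $ZZ'\sim\mu_\theta$. We evaluate $u$ and $Q$ at $ZZ'$. Set
\[
\xi_j=\chi_j(ZZ'),\qquad \xi_j'=\E[\xi_j\mid Z],\qquad \xi''_j=\E[\xi_j\mid Z'].
\]
The variables $\xi_j'$ and $\xi_j''$ are independent, and their variances are
\[
\alpha=\frac{\theta^2(1-\eta^2)}{\eta^2(1-\theta^2)},\qquad \gamma=\frac{\eta^2-\theta^2}{1-\theta^2}.
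\]
Let $A_e=I_{\xi'}(q_e)$ for the global indices $e$, and let $\Gamma=I_{\xi''}(q_a)$. Then $F(A)$ is a function of $Z$, and $\Gamma$ is a function of $Z'$.

For each fixed $z'$, the function $v(z)=u(zz')$ is odd. By Lemma~\ref{lem:weight} with parameter $\eta$, uniformly in $z'$,
\[
\E_Z\big[F(A)\,\ell(v)\big]=\E_Z\big[F(A)\,(f_\eta v-\lambda(v))\big]+o(1).
\]
The expression $f_\eta v-\lambda(v)$ is maximized pointwise by the odd function $v^*=\artanh(\theta f_\eta)$. Applying the lemma to $v^*$, and then using (\ref{eq:martingale}), we obtain for all $z'$
\begin{equation}\label{eq:optimal}
\E_Z\big[F(A)\,\ell(u(Zz'))\big]\le\E\big[F(A)\,\ell(v^*)\big]+o(1)\le\E\big[F(A)\,\ell(u(ZZ'))\big]+\delta+o(1).
\end{equation}
Here $\delta=K\sqrt{M(\eta)-M(\theta)}$, and $K$ depends only on $\theta$ and $F$.

By Lemma~\ref{lem:moments}, $(Q,A,\Gamma)$ converges to a Gaussian family $(g,A^\infty,\Gamma^\infty)$, and $u$ converges to $\phi(g)$ jointly with it. If $k$ is the order of $q_a$, then $\Var\Gamma^\infty=\Cov(\Gamma^\infty,g_a)=\gamma^k>0$. The pair $(g_a,\Gamma^\infty)$ is independent of $A^\infty$ and of the other $g_e$. So conditioning on $\Gamma^\infty=x$ only changes the law of $g_a$, to $N(x,1-\gamma^k)$. Let $\rho_x$ be the density of this law with respect to $N(0,1)$.

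Multiply (\ref{eq:optimal}) by an arbitrary nonnegative bounded continuous function of $\Gamma(z')$, average over $z'$, and pass to the limit. We get
\[
\E\big[F(A^\infty)\,\ell(\phi)\,\rho_x(g_a)\big]\le\E\big[F(A^\infty)\,\ell(\phi)\big]+\delta
\]
for almost every $x$, and by continuity for every $x$.

Now let $\eta$ decrease to $\theta$. Then $\delta\to0$, since $\theta$ is a continuity point of $M$. Also $\gamma\to0$ and $\alpha\to1$. If $q_e$ has order $k_e$, then $\E(A_e^\infty-g_e)^2=1-\alpha^{k_e}\to0$. Therefore
\[
\E\big[F(g_*)\,\ell(\phi)\,e^{xg_a-x^2/2}\big]\le\E\big[F(g_*)\,\ell(\phi)\big]\qquad\text{for all real }x .
\]
Equality holds at $x=0$, so the derivative there vanishes. This is (\ref{eq:envelope}). \qed

\section{Proof of Theorem~\ref{thm:structure}}\label{sec:structure}

Let $D$ be a set of $d\ge2$ positions, and let $\cT\subseteq\cE_D$ be the space of spread $\mathbf G$-fixed tensors. We represent its elements by invariant tensors which vanish whenever two indices coincide. For distinct $i,k\in D$, define the \emph{slices}
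\[
\sigma_iT=\sqrt n\ T|_{x_i=0}\in\cE_{D\setminus\{i\}},\qquad
\sigma_{ik}T=\sqrt{n(n-1)}\ T|_{x_i=0,\,x_k=1}\in\cE_{D\setminus\{i,k\}} .
\]
By double transitivity, both maps are isometries, and the image of $\sigma_i$ is exactly the space of spread $\mathbf G_0$-fixed tensors.

Consider the decomposition of $\sigma_iT$ into typed summands from Section~\ref{sec:types}. Since $\sigma_iT$ is fixed by $\mathbf G_0$, only the types $*$ and $0$ occur. Let $(\sigma_iT)^{(N)}$ be the sum of the components with exactly $N$ blocks of type $0$. The key step is the following claim.

\begin{theorem}\label{thm:key}
Let $T\in\cT$ be symmetric, and let $t=\sigma_iT$. Then either $t=t^{(0)}$, or
\[
\|t^{(1)}\|^2>\sum_{N\ge2}\|t^{(N)}\|^2 .
\]
\end{theorem}

We first deduce Theorem~\ref{thm:structure}. Expand $\Psi$ in the basis $\chi_S$. For $k\ge1$, define an invariant symmetric tensor by
\[
T_k(x_0,\dots,x_k)=\frac{\widehat\Psi(\{x_0,\dots,x_k\})}{k!\sqrt{n(1-\theta^2)}}
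\]
for distinct indices, and by zero otherwise. If $t_k$ is its slice at the first position, then $I_\chi(t_k)$ is the part of degree $k$ of $u$. So $T_k$ has bounded norm and belongs to $\cT$. The bound on the total influence gives $\sum_kk\cdot k!\|t_k\|^2<\infty$, and
\[
\lim_{L\to\infty}\lim_n\Big\|u-\E u-\sum_{k\le L}I_\chi(t_k)\Big\|_2=0 .
\]

Each $t_k^{(N)}$ is symmetric. By Lemma~\ref{lem:split}, it is a limit of linear combinations of products of spread primitive tensors, $N$ of type $0$ and the others of type $*$. (The projections on these two types preserve spread tensors, by the third claim of Lemma~\ref{lem:types}.) Only countably many factors are needed. Symmetrizing a factor does not change $I_\chi$ of the product, and it preserves the properties just listed.

For each order and each of the two types, choose an orthogonal basis of the closed span of the symmetrized factors, normalized so that $\|I_\chi(q_a)\|_2\to1$. Label the tensors of type $*$ global and those of type $0$ local. The global ones have $H$-invariant representatives by Lemma~\ref{lem:types}.

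By Lemma~\ref{lem:moments}, the map $P\mapsto P(Q)$ is an isometry in the limit. Under its closure, $I_\chi(t_k^{(N)})$ corresponds to a function $\phi_{k,N}$ of local Hermite degree $N$ and of total Hermite degree at most $k$. These functions are orthogonal, and $\|\phi_{k,N}\|_2^2=k!\|t_k^{(N)}\|^2$. Put
\[
\phi=\lim_n\E u+\sum_{k,N}\phi_{k,N}.
\]
The first claim of the theorem holds by construction. The second holds since the Hermite tail of $\phi$ above degree $L$ has squared norm at most $\sum_{k>L}k!\|t_k\|^2$. The third follows by summing Theorem~\ref{thm:key} over $k$. \qed

\subsection{Proof of Theorem~\ref{thm:key}}

We define two families of orthogonal projections on $\cT$. For $B\subseteq D$, let $S_B$ be the projection on $\cE_B\otimes\cE_{D\setminus B}$. For $i\in D$ and $B\subseteq D\setminus\{i\}$, let $S_{i,B}$ act on the slice $\sigma_iT$ as the projection on $\cE_B\otimes\cE_{D\setminus(B\cup\{i\})}$. These projections commute with the group action and preserve spread tensors, so they do act on $\cT$. Neither changes when $B$ is replaced by its complement, taken in $D$ and in $D\setminus\{i\}$ respectively.

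The proof relies on three claims.

\begin{proposition}\label{pro:commute}
For $B\subseteq D\setminus\{i\}$, on $\cT$ we have
\[
\sigma_iS_B=\Pi_B^*\sigma_i,\qquad \sigma_iS_{i,B}=\Pi^0_B\sigma_i .
\]
For $B\subseteq D\setminus\{i,k\}$ we have
\[
\sigma_{ik}S_B=\Pi_B^*\sigma_{ik},\qquad \sigma_{ik}S_{i,B}=\Pi_B^0\sigma_{ik},\qquad \sigma_{ik}S_{k,B}=\Pi^1_B\sigma_{ik}.
\]
Consequently, all the projections $S_B$ and $S_{i,B}$ commute.
\end{proposition}

So $\cT$ is a finite orthogonal sum of joint eigenspaces. A nonzero joint eigenspace determines a partition $\pi$ of $D$ and partitions $\pi_i$ of $D\setminus\{i\}$. Namely, $S_B=1$ on it if and only if $B$ is a union of blocks of $\pi$, and $S_{i,B}=1$ if and only if $B$ is a union of blocks of $\pi_i$.

By the first identity, the blocks of $\pi_i$ of type $*$ are exactly the blocks of $\pi$ not containing $i$. Let $K$ be the block of $\pi$ containing $i$. Then the blocks of $\pi_i$ of type $0$ form a partition of $K\setminus\{i\}$. Let $N_i$ be their number, and for $k\in K\setminus\{i\}$ let $b_i(k)$ be the one containing $k$.

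\begin{proposition}\label{pro:blocks}
For distinct $i,k$ in a block $K$ of $\pi$,
\begin{equation}\label{eq:tree}
b_i(k)\cup b_k(i)=K\qquad\text{and}\qquad b_i(k)\cap b_k(i)\ne\emptyset .
\end{equation}
\end{proposition}

\begin{lemma}\label{lem:leaves}
Let $|K|\ge2$. Suppose that for each $i\in K$ we are given a partition of $K\setminus\{i\}$ into $N_i$ blocks, and that (\ref{eq:tree}) holds for all $i\ne k$. Then more than half of the elements $i\in K$ have $N_i=1$.
\end{lemma}

One may think of $K$ as a set of vertices of a tree, and of the blocks at $i$ as the branches at $i$. The second condition in (\ref{eq:tree}) says that no two vertices of $K$ are adjacent.

We now prove Theorem~\ref{thm:key}. Write $T=\sum_eT_e$ along the joint eigenspaces. For every position $i$,
\[
\|(\sigma_iT)^{(N)}\|^2=\sum_{e:\,N_i(e)=N}\|T_e\|^2,
\]
and by symmetry the left hand side does not depend on $i$. Summing over $i$ gives
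\[
d\Big(\|t^{(1)}\|^2-\sum_{N\ge2}\|t^{(N)}\|^2\Big)=\sum_e\|T_e\|^2\Big(\#\{i:N_i(e)=1\}-\#\{i:N_i(e)\ge2\}\Big).
\]
A singleton block of $\pi$ has $N_i=0$ and contributes nothing to the last bracket. By Proposition~\ref{pro:blocks} and Lemma~\ref{lem:leaves}, each larger block contributes at least $1$. So the sum is positive unless $t=t^{(0)}$. \qed

\subsection{Proof of Proposition~\ref{pro:commute}}

Let $T\in\cT$ and $t=\sigma_iT$. The projection of $t$ on $\cE_B\otimes\cE_{D\setminus(B\cup\{i\})}$ is fixed by $\mathbf G_0$, so it lies in the tensor product of the compact parts. Hence it equals $\Pi_B^0t$. In the same way, $S_BT=\Pi_B^*T$.

The projection $\Pi_B^0$ is the strong limit of the projections on $V\otimes\cE$, as $V$ increases over the finite dimensional $\mathbf G_0$-invariant subspaces of $\cE_B$. By Lemma~\ref{lem:types}, such a projection is represented by a $G_0$-invariant projection $\Pi_n$ of bounded rank, acting on the positions in $B$ only.

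Let $k\notin B$. The operator $\Pi_n$ preserves the space of $G_0$-invariant tensors which vanish when $x_k=0$. On this space the map $t\mapsto\sqrt{n-1}\,t|_{x_k=1}$ is an isometry, and it commutes with $\Pi_n$. Passing to the limit in $n$ and then in $V$ gives $\sigma_{ik}S_{i,B}=\Pi_B^0\sigma_{ik}$. The identity for $S_{k,B}$ follows by exchanging the roles of the points $0$ and $1$. The two identities for $S_B$ follow in the same way, using $G$-invariant projections.

It remains to check commutation. The $S_B$ commute by Lemma~\ref{lem:split}. To compare $S_{i,B}$ with $S_{i,B'}$ or with $S_{B'}$, we may assume that $i\notin B'$, and apply the isometry $\sigma_i$. To compare $S_{i,B}$ with $S_{k,B'}$ for $k\ne i$, pass to complements so that $k\notin B$ and $i\notin B'$, and apply $\sigma_{ik}$. In each case we obtain two of the commuting projections of Section~\ref{sec:types}. \qed

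\subsection{Proof of Proposition~\ref{pro:blocks}}

Let $T\ne0$ belong to the joint eigenspace. Choose a typed partition of $D\setminus\{i,k\}$ on which $\sigma_{ik}T$ has a nonzero component. By Proposition~\ref{pro:commute}, its blocks of type $0$ are the blocks of $\pi_i$ contained in $K\setminus\{k\}$. Its blocks of type $1$ are the blocks of $\pi_k$ contained in $K\setminus\{i\}$. Blocks of different types are disjoint. So no element of $K\setminus\{i,k\}$ lies outside both $b_i(k)$ and $b_k(i)$. Since $k\in b_i(k)$ and $i\in b_k(i)$, this proves the first claim.

Suppose that $b_i(k)\cap b_k(i)=\emptyset$. Put
\[
A=D\setminus\big(b_i(k)\cup\{i\}\big),\qquad B=K\setminus\big(b_k(i)\cup\{k\}\big).
\]
Then $D\setminus\{i,k\}=A\sqcup B$, and $S_{i,A}T=S_{k,B}T=T$. Hence $\sigma_{ik}T\in\cC_A^0\otimes\cC_B^1$. So there are $v\in\cC^0_A$ and $w\in\cC_B^1$ with $\ip{\sigma_{ik}T,v\otimes w}\ne0$. By Lemma~\ref{lem:types}, we may take $v$ to be $H_0$-invariant and $w$ to be $H_1$-invariant.

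Let $\tilde v$ be the $H$-invariant tensor on $A\cup\{i\}$ whose restriction to $x_i=0$ is $v/\sqrt n$. Let $\tilde w$ be the $H$-invariant tensor on $B\cup\{k\}$ whose restriction to $x_k=1$ is $w/\sqrt n$. Their norms are those of $v$ and $w$. Since $H$ is doubly transitive, all pairs $x_i\ne x_k$ contribute equally to $\ip{T,\tilde v\otimes\tilde w}$. Therefore
\[
\ip{T,\tilde v\otimes\tilde w}=\sqrt{\frac{n-1}n}\ \ip{\sigma_{ik}T,v\otimes w},
\]
which does not tend to zero. So $S_{A\cup\{i\}}T\ne0$, and $A\cup\{i\}$ is a union of blocks of $\pi$. This is impossible, since it contains $i$ and does not contain $k$. \qed

\subsection{Proof of Lemma~\ref{lem:leaves}}

Fix a root $r\in K$. For $i\ne r$ let $L(i)=K\setminus b_i(r)$, and let $L(r)=K$. Thus $L(i)$ consists of $i$ and of the blocks at $i$ which do not contain $r$.

Let $B$ be a block at $i$ with $r\notin B$, and let $k\in B$. The first part of (\ref{eq:tree}) gives $r\in b_k(i)$, and then $L(k)=K\setminus b_k(i)\subseteq B$. The second part shows that this inclusion is proper. If $i,k\ne r$ and neither lies in the set $L$ of the other, then $b_i(k)=b_i(r)$ and $b_k(i)=b_k(r)$. In this case (\ref{eq:tree}) shows that $L(i)$ and $L(k)$ are disjoint. So any two of the sets $L(\cdot)$ are nested or disjoint. It follows that $B$ is a disjoint union of \emph{at least two} of them.

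Give an element weight $1$ if $N_i=1$, and weight $-1$ otherwise. We show by induction on $|L(i)|$ that each $L(i)$ has total weight at least $1$. If $L(i)=\{i\}$, then $N_i=1$. Otherwise $L(i)\setminus\{i\}$ consists of one or more blocks, each of weight at least $2$ by the induction hypothesis. Taking $i=r$ proves the lemma. \qed

\section{Appendix: Proof of the variance inequality}

\subsubsection*{Proof of Proposition~\ref{pro:variance}}

Let $x(v)=\tanh v/\tanh\beta$. Then $s(v)=v\,x(v)$, $\lambda'=x$, and $s(\beta)=\beta$. Let $V,V'$ be independent copies of $|U|$. Since $\lambda$ is even,
\[
2\Var\lambda(U)=\E\big(\lambda(V)-\lambda(V')\big)^2,\qquad 2\Var U=\E\big[V^2+V'^2-2s(V)s(V')\big].
\]
We have $0\le s(v)\le v$ on $[0,\beta]$. So it suffices to show that for $0\le a\le b\le\beta$,
\begin{equation}\label{eq:pair}
2\big(\lambda(b)-\lambda(a)\big)^2-\big(s(b)-s(a)\big)^2\le a^2-s(a)^2 .
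\end{equation}

\emph{Reduction to $b=\beta$.} The function $\Delta=\sqrt2\,\lambda-s$ has derivative
\[
\Delta'(v)=x(v)\Big(\sqrt2-1-\frac{2v}{\sinh2v}\Big),
\]
which changes sign at most once, from negative to positive. Hence $\Delta(b)-\Delta(a)\le\delta$, where $\delta=\max\{0,\Delta(\beta)-\Delta(a)\}$. Since $s$ and $\lambda$ increase, the left hand side of (\ref{eq:pair}) is at most $2\delta(s(\beta)-s(a))+\delta^2$. This is either zero or the value of that left hand side at $b=\beta$. So it remains to prove
\begin{equation}\label{eq:one}
2\Big(\int_a^\beta x(v)\,dv\Big)^2\le\beta^2+a^2-2\beta a\,x(a).
\end{equation}

\emph{Reduction to $\beta=2$.} Put $a=t\beta$ and $y_\beta(\tau)=\tanh(\tau\beta)/\tanh\beta$. Then (\ref{eq:one}) reads
\[
2\Big(\int_t^1y_\beta(\tau)\,d\tau\Big)^2\le1+t^2-2t\,y_\beta(t).
\]
For $0<\tau\le1$, the logarithmic derivative of $y_\beta(\tau)$ in $\beta$ is $\frac1\beta\big(\frac{2\tau\beta}{\sinh2\tau\beta}-\frac{2\beta}{\sinh2\beta}\big)\ge0$. So it is enough to treat $\beta=2$.

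\emph{The case $\beta=2$.} Let $J(a)=\lambda(2)-\lambda(a)$ and $E(a)=4+a^2-4a\,x(a)-2J(a)^2$. We need $E\ge0$ on $[0,2]$. Using $J'=-x$ and $x''=-2x'\tanh a$, we get
\[
E''=2-4x^2+x'\,(4J-8+8a\tanh a).
\]
Now $J\le2$, $a/\cosh a\le1/\sqrt2$, and $\tanh a/\cosh a\le\frac12$. Therefore
\[
E''\le2-4x^2+\frac{2\sqrt2}{\tanh2}\le5-4x^2 .
\]
We have $E(2)=0$, and the following values, rounded down:
\[
\begin{array}{c|ccccc}
a&0&0.4&0.8&1.2&1.6\\ \hline
E(a)&0.221&0.182&0.133&0.138&0.133
\end{array}
\]
On $[0,1.6]$, comparison with linear interpolation gives $E\ge0.13-5\cdot(0.4)^2/8>0$. On $[1.6,2]$ we have $x\ge0.95$, and so $E''\le1.4$. There the same comparison gives
\[
E(a)\ge(2-a)\Big(\frac{0.13}{0.4}-0.7\,(a-1.6)\Big)\ge0 .
\]
This completes the proof. \qed

\end{document}
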